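\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\co[1]{\overline{#1}}
\newcommand{\bw}{\mathsf{bw}}
\newcommand{\rk}{\operatorname{\mathsf{rk}}}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\title{Branch-width of represented matroids in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be an $n$-element matroid given by a standard representation with $z$ non-zero entries over an arbitrary field, and let $k$ be a positive integer.
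We give a deterministic algorithm that finds a branch-decomposition of $M$ of width at most $k$, or shows that there is none, in time $2^{O(k)}z+2^{O(k^2)}n$, where field operations have unit cost.
For fixed $k$, this is linear in the size of the input, even when the matrix is sparse.
The previous best algorithm, due to Choi, Korhonen, and Oum (2026), takes time $O_{k,\F}(n^2)$ and requires the field $\F$ to be finite.
For an arbitrary $n\times n$ representation, we obtain the running time $O(n^\omega)+O_k(n^2)$ over every field, where $\omega$ is the matrix multiplication exponent.

The same algorithm decides in time $2^{O(k)}m+2^{O(k^2)}n$ whether a graph with $n$ vertices and $m$ edges has rank-width at most $k$.
This removes the factor $n^{o(1)}$ from the algorithm of Korhonen and Soko\l{}owski [STOC 2024].
Consequently, monadic second-order properties of graphs of bounded clique-width can be decided in linear time without a decomposition in the input.

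We also show that, for arbitrary representations over any field, approximating branch-width within any function of the optimum is as hard as testing singularity.
For algebraic computation trees in characteristic zero, it follows that the exponent $\omega$ is optimal.
\end{abstract}

\section{Introduction}\label{sec:intro}

A matrix $A$ over a field $\F$, with columns indexed by a finite set $E$, defines a matroid $M=M(A)$ on $E$.
The \emph{rank} $r(X)$ of a set $X\subseteq E$ is the dimension of the span of its columns, and $A$ is called a \emph{representation} of $M$.
The \emph{connectivity function} of $M$ is
\[ \lambda_M(X)=r(X)+r(E\setminus X)-r(E). \]
A \emph{branch-decomposition} of $M$ arranges the elements of $E$ as the leaves of a tree of maximum degree~$3$.
Each edge of the tree separates $E$ into two sets, and the \emph{width} of the decomposition is the largest value of $\lambda_M$ on such a set.
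The least possible width is the \emph{branch-width} $\bw(M)$, a notion due to Robertson and Seymour~\cite{RS1991}.

Branch-decompositions support dynamic programming on matroids, much as tree-decompositions do on graphs~\cite{Hlineny2006}, and so one wants to find them quickly.
For graphs and fixed $k$, decompositions of width at most $k$ can be found in linear time, by Bodlaender~\cite{Bodlaender1996} for tree-width and by Bodlaender and Thilikos~\cite{BT1997} for branch-width.
For $n$-element matroids, the known algorithms are of two kinds.
\begin{enumerate}[label=\rm(\alph*)]
\item Over a finite field $\F$, Hlin\v{e}n\'y~\cite{Hlineny2005} gave an approximation algorithm, and Hlin\v{e}n\'y and Oum~\cite{HO2008} and Jeong, Kim, and Oum~\cite{JKO2021} gave exact algorithms, all running in time $O_{k,\F}(n^3)$.
Recently, Choi, Korhonen, and Oum~\cite{CKO2026} reduced this to $O_{k,\F}(n^2)$, plus the time for one Gaussian elimination.
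\item Over an infinite field, the first exact fixed-parameter algorithm is that of Korhonen and Oum~\cite{KO2026}.
It works for every matroid and takes time $2^{O(k)}\gamma n^{2.5}\log^2 n+2^{O(k^2)}\gamma n$, where $\gamma$ is the time for one rank computation.
The quadratic algorithm of~\cite{CKO2026} extends to infinite fields only when the matrix has boundedly many distinct entries, and it then returns a decomposition whose width may be doubly exponential in $k$.
\end{enumerate}
In this paper we give an exact algorithm that runs in linear time over every field.
All our algorithms are deterministic, and an arithmetic operation or an equality test in the field counts as one step.

\subsection{Standard representations}

A representation is \emph{standard} if it has the form $(I\mid A)$, up to the order of the columns.
We assume that it is given as the list of its non-zero entries.
Here is our main result.

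\begin{theorem}\label{thm:main}
Let $M$ be a matroid on $n\ge2$ elements, given by a standard representation with $z$ non-zero entries over an arbitrary field, and let $k$ be a positive integer.
\begin{enumerate}[label=\rm(\roman*)]
\item In time $2^{O(k)}z+2^{O(k^2)}n$, we can find a branch-decomposition of $M$ of width at most $k$ or conclude that $\bw(M)>k$.
\item In time $2^{O(k)}(n+z)$, we can find a branch-decomposition of $M$ of width at most $4k$ or conclude that $\bw(M)>k$.
\end{enumerate}
The hidden constants do not depend on the field.
\end{theorem}

Since $z\le n^2$, this contains the quadratic bound of~\cite{CKO2026}.
The dependence on $k$ in (i) matches that of~\cite{KO2026}.
The algorithm uses the field only for Gaussian elimination on submatrices of the input with at most $2^{O(k)}$ rows or at most $2^{O(k)}$ columns, sometimes with a block replaced by zeros.
So for a matrix of $b$-bit integers, the cost of exact arithmetic adds only a factor $2^{O(k)}b^{O(1)}$.

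\subsection{General representations}

Fix a constant $\omega>2$ such that two $n\times n$ matrices can be multiplied with $O(n^\omega)$ field operations; one may take $\omega<2.3714$~\cite{ADWXXZ2025}.
Fast Gaussian elimination~\cite{IMH1982} brings an $m\times n$ representation into standard form in time $O(mn\min(m,n)^{\omega-2})$; see~\cite[Lemma~3.1]{CKO2026}.
If the matroid has rank $r$, then the result has at most $rn$ non-zero entries.
Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}\label{cor:general}
Let $M$ be a matroid of rank $r$ given by an $m\times n$ matrix over an arbitrary field, where $n\ge2$, and let $k$ be a positive integer.
In time
\[ O(mn\min(m,n)^{\omega-2})+2^{O(k)}rn+2^{O(k^2)}n, \]
we can find a branch-decomposition of $M$ of width at most $k$ or conclude that $\bw(M)>k$.
\end{corollary}

\subsection{Main idea}

The algorithm of~\cite{CKO2026} encodes the entries of the matrix by vertices of a graph, which is why their number must be bounded.
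We work with the matrix itself.
Like Bodlaender~\cite{Bodlaender1996}, we shrink the instance by a constant factor again and again, and then undo these steps.

To shrink the instance, we merge small \emph{titanic} sets, defined in Section~\ref{sec:prelim}, into single elements.
However many times we do so, the branch-width stays at most $3k$, and the merged instance is described by a submatrix of the input.
Korhonen and Oum~\cite{KO2026} showed that a cut with two titanic sides occurs in some optimal branch-decomposition, and that every large instance of small branch-width has such a cut with many elements on both sides.
We apply their result to instances of size $2^{O(k)}$ while undoing the merges.
This cuts the input into pieces of size $2^{O(k)}$, which can be decomposed independently.

It remains to find the merges.
They are easy to read off from a decomposition of bounded width, and so inserting one element at a time gives a quadratic algorithm.
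To reach linear time, we look at the graph formed by the non-zero entries.
Suppose that all but a small fraction of its vertices have degree at most $D$.
We show how to divide most of the vertices, in time $O_k(nD)$, into sets whose closed neighborhoods have size $O_k(D)$ and which have low connectivity to the rest on average.
Running the quadratic algorithm on each of these sets also takes time $O_k(nD)$ in total, and it yields enough merges to halve $n$.
The threshold $D$ may grow from round to round, but the products $nD$ sum to $O_k(z)$.

The division is the main new ingredient.
It rests on the fact that a cut of rank $k$ contains no triangular submatrix of order $k+1$ with non-zero diagonal.
Its first step adapts the repeated breadth-first layering of Klein, Plotkin, and Rao~\cite{KPR1993}, with the rank of a cut as the measure of progress.

\subsection{Applications to rank-width and clique-width}

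The \emph{rank-width} of a graph, introduced by Oum and Seymour~\cite{OS2006}, is defined like branch-width, except that a cut is measured by the rank of its adjacency matrix over $\F_2$.
The corresponding decompositions are called \emph{rank-decompositions}.
For a graph with $n$ vertices and $m$ edges, a rank-decomposition of width at most $k$ can be found in time $O_k(n^3)$ by Hlin\v{e}n\'y and Oum~\cite{HO2008}, in time $O_k(n^2)$ by Fomin and Korhonen~\cite{FK2024}, and in time $O_k(n\cdot2^{\sqrt{\log n}\log\log n})+O(m)$ by Korhonen and Soko\l{}owski~\cite{KS2024}.
We obtain linear time for every fixed $k$.

\begin{theorem}\label{thm:rankwidth}
Let $G$ be a graph with $n\ge2$ vertices and $m$ edges, and let $k$ be a positive integer.
In time $2^{O(k)}m+2^{O(k^2)}n$, we can find a rank-decomposition of $G$ of width at most $k$ or conclude that the rank-width of $G$ is more than $k$.
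If we allow the decomposition to have width at most $4k$, then time $2^{O(k)}(n+m)$ suffices.
The same holds for directed graphs, and for $\sigma$-symmetric $n\times n$ matrices with $m$ non-zero entries over an arbitrary field.
\end{theorem}

Note that the coefficient of $m$ depends on $k$ in our bound, while it does not in~\cite{KS2024}.
The previous bound for directed graphs, and for $\sigma$-symmetric matrices over a fixed finite field, was $O_k(n^2)$~\cite{CKO2026}.

Courcelle, Makowsky, and Rotics~\cite{CMR2000} proved that every property expressible in $\mathrm{MSO}_1$, the monadic second-order logic with quantifiers over vertex sets, can be decided in linear time on graphs given by a clique-width expression with boundedly many labels.
The expression no longer needs to be supplied.

\begin{corollary}\label{cor:mso}
Given $k$ and a graph with $n$ vertices, $m$ edges, and rank-width at most $k$, we can find a clique-width expression for it with $2^{O(k)}$ labels in time $2^{O(k)}(n+m)$.
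Hence every fixed $\mathrm{MSO}_1$ property can be decided in time $O(n+m)$ on graphs of bounded clique-width.
\end{corollary}

\subsection{Lower bound}

Choi, Korhonen, and Oum~\cite{CKO2026} showed that, for general representations, it is as hard to approximate branch-width as to test singularity.
Their reductions exclude the ratio $1.5$ over fields with at least four elements, and ratios below $2$ over sufficiently large fields.
We extend this to every approximation guarantee and every field.

\begin{theorem}\label{thm:lower}
Fix a field $\F$, integers $0\le k\le g$, and a real $\alpha\ge2$.
Suppose that some algorithm, given an $n\times n$ matrix $A$ over $\F$, correctly concludes in time $O(n^\alpha)$ that $\bw(M(A))>k$ or that $\bw(M(A))\le g$.
Then singularity of $n\times n$ matrices over $\F$ can be decided in time $O(n^\alpha)$.
\end{theorem}

With a theorem of Andrews~\cite{Andrews2022}, this gives an unconditional lower bound for \emph{algebraic computation trees}, which access the input only through arithmetic operations and equality tests, as our algorithm does.
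Let $\omega_\F$ be the infimum of the exponents achievable for matrix multiplication over $\F$.

\begin{corollary}\label{cor:trees}
If $\F$ has characteristic zero and the task in Theorem~\ref{thm:lower} is solved by algebraic computation trees of depth $O(n^\alpha)$, then $\alpha\ge\omega_\F$.
\end{corollary}

\subsection{Overview}

Section~\ref{sec:prelim} collects facts on connectivity functions and titanic sets.
Section~\ref{sec:matrices} restates the problem in terms of partitioned matrices and defines merge sequences.
Section~\ref{sec:unmerge} turns a merge sequence into an optimal branch-decomposition, and Section~\ref{sec:quadratic} deduces the quadratic algorithm.
Section~\ref{sec:division} constructs the division, which we use in Section~\ref{sec:linear} to prove Theorem~\ref{thm:main}.
Section~\ref{sec:graphs} contains the applications to graphs and Section~\ref{sec:lower} the lower bounds.

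\section{Preliminaries}\label{sec:prelim}

When the ground set $V$ is clear, we write $\co X=V\setminus X$.
A set $Q$ \emph{splits} a set $X$ if $X\cap Q$ and $X\setminus Q$ are both nonempty.
The parts of a partition are nonempty, but a \emph{tripartition} of $X$ is any triple of disjoint, possibly empty sets with union $X$.
In a graph, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$.
The $O_k(\cdot)$-notation hides factors that depend only on $k$.

\subsection{Connectivity functions and branch-width}

A \emph{connectivity function} on a finite set $V$ is a function $f\colon2^V\to\mathbb Z_{\ge0}$ such that $f(\emptyset)=0$, $f(X)=f(\co X)$, and $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y\subseteq V$.
Applying the last inequality to $X$ and $\co Y$ gives
\begin{equation}\label{eq:posi}
f(X)+f(Y)\ge f(X\setminus Y)+f(Y\setminus X).
\end{equation}
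In particular, both $f(X\cup Y)$ and $f(X\setminus Y)$ are at most $f(X)+f(Y)$.

A \emph{branch-decomposition} of $f$ is a tree whose leaves are the elements of $V$ and whose other nodes have degree $3$.
It \emph{displays} $X$ if $X$ is the set of leaves on one side of some edge, and its \emph{width} is the maximum of $f(X)$ over displayed sets $X$.
The \emph{branch-width} $\bw(f)$ is the minimum width, or $0$ if $\abs V\le1$.
We use the standard fact that, for every $K\subseteq V$ with $\abs K\ge2$, every branch-decomposition displays a set $Q$ with $\abs{K\cap Q},\abs{K\setminus Q}\ge\abs K/3$.

For a partition $\cP$ of $V$, the formula $f^{\cP}(\cX)=f(\bigcup\cX)$ defines a connectivity function on $\cP$.

\begin{lemma}\label{lem:clusters}
Let $T$ be a branch-decomposition of $f$ of width at most $\ell$, let $S\subseteq V$, and let $s$ be a positive integer.
Given $T$, in time $O(\abs V)$ we can partition $V$ into at most $\max(1,5\abs S/s)$ sets $Q$, each satisfying $\abs{Q\cap S}\le s$ and $f(Q)\le2\ell$.
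\end{lemma}
\begin{proof}
If $\abs S\le s$, take $\{V\}$.
Otherwise subdivide an edge of $T$ to create a root.
Going from the leaves to the root, select a node whenever more than $s$ elements of $S$ lie below it and not below a previously selected node.
At most $\abs S/s$ nodes are selected, and none is a leaf.
Closing this set under lowest common ancestors gives a set $J$ of at most $2\abs S/s$ non-leaf nodes.

The forest $T-J$ has at most $2\abs J+1\le5\abs S/s$ components.
Each of them contains at most $s$ elements of $S$, because its top node was not selected.
Each is joined to $J$ by at most one edge going up and at most one edge going down, and so the set $Q$ of elements in it has $f(Q)\le2\ell$.
We output the nonempty sets $Q$.
\end{proof}

\subsection{Titanic sets}

Following~\cite{RS1991}, a set $X\subseteq V$ is \emph{titanic} for $f$ if every tripartition $(X_1,X_2,X_3)$ of $X$ has a member with $f(X_i)\ge f(X)$.
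Singletons and sets with $f(X)=0$ are titanic.
A partition is \emph{titanic} if all its parts are.
We use the following known results.

\begin{lemma}[Hlin\v{e}n\'y and Oum~{\cite[Lemma~3.4]{HO2008}}]\label{lem:HO}
Let $\cP$ be a titanic partition of $V$.
If $\bw(f)\le k$ and $f(X)\le k$ for all $X\in\cP$, then $\bw(f^\cP)\le k$.
\end{lemma}

\begin{theorem}[Oum and Seymour~\cite{OS2006}; Korhonen and Oum~\cite{KO2026}]\label{thm:KO}
Let $k\ge1$, and let $f$ be a connectivity function on $n\ge2$ elements that can be evaluated in time $\gamma$ and satisfies $f(\{v\})\le k$ for all $v$.
Task {\rm(a)} below can be done in time $2^{O(k^2)}\gamma n^{O(1)}$, and the other tasks in time $2^{O(k)}\gamma n^{O(1)}$.
\begin{enumerate}[label=\rm(\alph*)]
\item Find a branch-decomposition of width at most $k$, or conclude that $\bw(f)>k$.
\item Find a branch-decomposition of width at most $4k$, or conclude that $\bw(f)>k$.
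\item Given $X$ with $f(X)\le k$, find a tripartition of $X$ into sets $X_i$ with $f(X_i)<f(X)$, or conclude that $X$ is titanic.
\item Given a branch-decomposition of width at most $k$, find a set $X$ such that $X$ and $\co X$ are both titanic and have size at least $n/3^{k+1}$.
\end{enumerate}
\end{theorem}

These are Theorem~1.1, Theorem~5.3, Proposition~3.3, and Proposition~4.1 of~\cite{KO2026}, respectively, and (b) goes back to~\cite{OS2006}.
The proof of the next lemma follows that of~\cite[Proposition~2.4]{KO2026}.

\begin{lemma}\label{lem:three}
Suppose that $\bw(f)\le k$.
If $X$ is titanic, then $f(X)\le3k$, and if $\co X$ is titanic as well, then $f(X)\le k$.
Moreover, $\bw(f^\cP)\le3k$ for every titanic partition $\cP$.
\end{lemma}
\begin{proof}
We may assume that $\abs V\ge3$.
Take a branch-decomposition of width at most $k$ and an edge with sides $Y$ and $\co Y$.
Since $X$ is titanic, we can name the sides so that $f(X\cap\co Y)\ge f(X)$.
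Then
\[ f(Y\setminus X)=f(X\cup\co Y)\le f(\co Y)+f(X)-f(X\cap\co Y)\le k. \]
Hence we can orient every edge away from a side $Y$ with $f(Y\setminus X)\le k$.
We can do this so that every edge at a leaf $v$ points away from $v$, because $f(\{v\}\setminus X)\le k$.
Some node has all its edges pointing toward it, and it is not a leaf.
Its three branches give a tripartition of $\co X$ into sets of value at most $k$.
This proves the first two claims, and the last follows from Lemma~\ref{lem:HO}.
\end{proof}

The next lemma lets us build titanic sets in stages.
Korhonen~\cite{Korhonen2025} uses a transitivity property of this kind for well-linked sets in hypergraphs.

\begin{lemma}\label{lem:transitive}
Let $\cP$ be a partition of $V$, and let $\cX\subseteq\cP$ consist of titanic sets.
If $\cX$ is titanic for $f^\cP$, then $X=\bigcup\cX$ is titanic for $f$.
\end{lemma}
\begin{proof}
Suppose not.
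Among the tripartitions $(X_1,X_2,X_3)$ of $X$ with $f(X_i)<f(X)$ for all $i$, choose one that splits as few members of $\cX$ as possible.
It splits some $Y\in\cX$, because $\cX$ is titanic.

As $Y$ is titanic, each $i$ satisfies $f(Y\cap X_i)\ge f(Y)$ or $f(Y\setminus X_i)\ge f(Y)$, and at least one $i$ satisfies the former.
In the former case let $X_i'=X_i\cup Y$, and otherwise let $X_i'=X_i\setminus Y$.
By submodularity and~\eqref{eq:posi}, respectively, $f(X_i')\le f(X_i)$.
The sets $X_i'$ cover $X$ and are disjoint outside $Y$.
While two of them contain $Y$, inequality~\eqref{eq:posi} allows us to remove $Y$ from one of the two and keep its value below $f(X)$.
We end with a tripartition that splits fewer members of $\cX$, a contradiction.
\end{proof}

\section{Converting represented matroids to partitioned matrices}\label{sec:matrices}

We use one kind of object for matroids, graphs, and the instances obtained from them by merging.
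A \emph{line} of a matrix is a row or a column.
A \emph{partitioned matrix} on a finite set $V$ is a matrix $A$ in which every line is \emph{owned} by one element of $V$.
For $X,Y\subseteq V$, let $A[X,Y]$ be the submatrix formed by the rows owned by elements of $X$ and the columns owned by elements of $Y$.
We define
\[ f_A(X)=\rk A[X,\co X]+\rk A[\co X,X]. \]
The following is well known; compare~\cite[Lemma~3.2]{CKO2026}.

\begin{lemma}\label{lem:matroid}
Let $M=M(I\mid A)$, and identify the rows of $A$ with the columns of $I$, so that the elements of $M$ are the lines of $A$.
If each line is its own owner, then $f_A=\lambda_M$.
For any assignment of owners, $f_A$ is a connectivity function.
\end{lemma}
\begin{proof}
Let $R$ be the set of rows and suppose that each line is its own owner.
Then $r(X)=\abs{X\cap R}+\rk A[\co X,X]$, and so $r(X)+r(\co X)-\abs R=f_A(X)$.
In general, $f_A(X)$ is the value of $\lambda_M$ on the set of lines owned by $X$.
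\end{proof}

We write $\bw(A)$ for $\bw(f_A)$, and we speak of branch-decompositions and titanic sets of $A$.
For $W\subseteq V$, we regard $A[W]=A[W,W]$ as a partitioned matrix on $W$.
Since $f_{A[W]}(X\cap W)\le f_A(X)$, we have $\bw(A[W])\le\bw(A)$.
The \emph{support graph} of $A$ has vertex set $V$, and distinct $u,v$ are adjacent if $A[\{u\},\{v\}]$ or $A[\{v\},\{u\}]$ is non-zero.
Thus $f_A(X)=0$ if and only if no edge leaves $X$.

For a positive integer $k$, a \emph{$k$-instance} is a partitioned matrix of branch-width at most $k$ in which every element owns at most $3k$ lines.
We first design our algorithms for $k$-instances, and deal with other inputs at the end of Section~\ref{sec:linear}.

\subsection{Sketches}

A set $L$ of lines owned by elements of $X$ \emph{represents} $X$ if the rows in $L$ span the row space of $A[X,\co X]$ and the columns in $L$ span the column space of $A[\co X,X]$.
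Then $f_A(X)\le\abs L$, with equality if $L$ is minimal.
These sets play the role of the representatives in~\cite{FK2024,KS2024}.

Let $\cP$ be a partition of $V$, and choose a set $L_Y$ representing each $Y\in\cP$.
The submatrix formed by the lines in $\bigcup_{Y\in\cP}L_Y$ is a partitioned matrix on $\cP$, in which $Y$ owns $L_Y$.
We call it a \emph{sketch} of $\cP$.

\begin{lemma}\label{lem:sketch}
Let $B$ be a sketch of $\cP$.
Then $f_B=f_A^\cP$, and every set that represents $\cX\subseteq\cP$ in $B$ represents $\bigcup\cX$ in $A$.
\end{lemma}
\begin{proof}
Let $X=\bigcup\cX$.
The rows of $A[X,\co X]$ that are kept in $B$ span its row space, and the columns that are kept span its column space.
Therefore its submatrix $B[\cX,\co\cX]$ has the same rank.
In particular, rows that span the row space of this submatrix also span the row space of $A[X,\co X]$.
The same argument applies to $A[\co X,X]$ and its columns.
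\end{proof}

\subsection{Merge sequences}

Let $A$ be a $k$-instance on $V$.
We maintain a partition $\cP$ of $V$ and a representing set $L_Y$ for each part $Y$.
At the start, the parts are the singletons, each represented by all of its lines.
A \emph{merge} takes a family $\cX\subseteq\cP$ of at least two parts that is titanic for $f_A^\cP$, replaces it by its union $X$, and chooses a minimal set $L_X\subseteq\bigcup_{Y\in\cX}L_Y$ representing $X$.
The \emph{size} of the merge is $\abs\cX$.
An \emph{$s$-merge sequence} is a sequence of merges of size at most $s$ that ends with the partition $\{V\}$.
We store it as a rooted tree labelled by the sets $L_X$.
Merging all current parts at once is always allowed, because $f_A(V)=0$.

By Lemma~\ref{lem:transitive}, all parts that ever occur are titanic.
Lemma~\ref{lem:three} then shows that, at all times,
\begin{equation}\label{eq:invariant}
\abs{L_Y}\le3k\text{ for every }Y\in\cP,\qquad\text{and}\qquad\bw(f_A^\cP)\le3k.
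\end{equation}

\begin{lemma}\label{lem:merge}
In this setting, let $\cX\subseteq\cP$ and $X=\bigcup\cX$.
Suppose that we are given a set $L$ of at most $\ell$ lines representing $\co X$, together with the entries of $A$ in which a line of $\bigcup_{Y\in\cX}L_Y$ meets another such line or a line of $L$.
Then in time $2^{O(k+\ell)}\abs\cX^{O(1)}$ we can perform merges within $\cX$ that leave at most $3^\ell$ parts in $X$.
\end{lemma}
\begin{proof}
If $X=V$, merge all parts.
Otherwise the given entries form a sketch of $\cX\cup\{\co X\}$, except for a diagonal block that does not affect its connectivity function.
By Lemma~\ref{lem:sketch}, we can evaluate $f_A^\cP$ on subsets of $\cX$.
Starting with $\cX$, which has value at most $\ell$, we use Theorem~\ref{thm:KO}(c) to replace any non-titanic family by at most three families of smaller value.
The recursion has depth at most $\ell$, and so it partitions $\cX$ into at most $3^\ell$ titanic families.
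We merge each one that has at least two members, and find its representing set by Gaussian elimination in the sketch.
\end{proof}

\section{From a merge sequence to a branch-decomposition}\label{sec:unmerge}

Let $A$ be a partitioned matrix on $V$, let $T$ be a tree, and let $\tau\colon V\to V(T)$.
For a node $t$, let $\cQ_t$ consist of the singletons $\{v\}$ with $\tau(v)=t$ and of the sets $\tau^{-1}(V(T'))$ for the components $T'$ of $T-t$.
We call $(T,\tau)$ a \emph{titanic tree} of $A$ if every $\cQ_t$ is a titanic partition of $V$, with at least three parts unless $T$ has only one node.
These trees are modelled on the superbranch decompositions of~\cite{Korhonen2025}.
By the condition on the number of parts, $T$ has at most $\abs V$ nodes.

With every node $t$ we store a sketch $A_t$ of $\cQ_t$, including its diagonal blocks.
In $A_t$, each element $v$ with $\tau(v)=t$ keeps all of its lines, and the other parts have minimal representing sets.

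\begin{lemma}\label{lem:glue}
Let $(T,\tau)$ be a titanic tree of $A$, where $\abs V\ge2$.
Then $\bw(A_t)\le\bw(A)$ for every node $t$.
Conversely, branch-decompositions of width at most $w$ of all the $A_t$ can be combined in time $O(\abs V)$ into a branch-decomposition of $A$ of width at most $w$.
\end{lemma}
\begin{proof}
Each part of $\cQ_t$ is a singleton, or is titanic and has a titanic complement.
So its value is at most $\bw(A)$ by Lemma~\ref{lem:three}, and the first claim follows from Lemmas~\ref{lem:HO} and~\ref{lem:sketch}.

For the second claim, each edge $tt'$ of $T$ corresponds to one leaf in the decomposition of $A_t$ and one in that of $A_{t'}$.
Delete these two leaves and join their neighbors.
Every set displayed by the resulting tree is the union of a family displayed in the decomposition of some $A_t$.
\end{proof}

Let $\theta_k=3^{12k+1}$.
We now construct a titanic tree with $\abs{\cQ_t}\le\theta_k$ for all $t$.
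Since the cost of reading an entry depends on how $A$ is stored, we account for it separately.
A \emph{query about a line} asks for the entries in which that line meets a given list of other lines.

\begin{proposition}\label{prop:unmerge}
Given a $k$-instance $A$ on $n\ge2$ elements and an $s$-merge sequence for it, we can find a titanic tree of $A$ with $\abs{\cQ_t}\le\theta_k$ for all $t$ in time $2^{O(k)}s^{O(1)}n$.
The algorithm reads $A$ through at most one query about each line, and each query lists at most $2^{O(k)}s$ lines.
\end{proposition}
\begin{proof}
Let $B_0=A$, and let $B_1,\ldots,B_m$ be the sketches after the successive merges; we do not construct them explicitly.
For $i=m,m-1,\ldots,0$, we maintain a titanic tree of $B_i$ with $\abs{\cQ_t}\le\theta_k$ for all $t$.
The matrix $B_m$ has one element and no lines, so we start with a single node.
By Lemma~\ref{lem:transitive}, titanic sets of $B_i$ correspond to titanic sets of $A$.
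Hence, by Lemma~\ref{lem:three}, every stored sketch has branch-width at most $3k$, and each of its elements owns at most $3k$ lines.

Suppose that the $i$-th merge replaces $\cX$ by $X$, and let $t=\tau(X)$.
To undo it, we map all members of $\cX$ to $t$.
The matrix $B_i$ is a sketch of a titanic partition of $B_{i-1}$.
So the parts coming from the edges of $T$ remain titanic by Lemma~\ref{lem:transitive}, and their representing sets remain valid by Lemma~\ref{lem:sketch}.
Only the sketch at $t$ has to change.
It gains the lines of $B_{i-1}$ that are not in $B_i$, and we fill them in with one query each.
Every line is gained at most once during the algorithm.
Now $\abs{\cQ_t}\le\theta_k+s$.

While some node $t$ has $\abs{\cQ_t}>\theta_k$, we do the following.
By Theorem~\ref{thm:KO}(b), we find a branch-decomposition of its sketch of width at most $12k$.
By Theorem~\ref{thm:KO}(d), we then partition $\cQ_t$ into two titanic families $\cX_1$ and $\cX_2$, each with at least two members.
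Their unions are titanic in $B_{i-1}$ by Lemma~\ref{lem:transitive}.
We replace $t$ by two adjacent nodes whose partitions are
\[ \cX_1\cup\Bigl\{\bigcup\cX_2\Bigr\}\qquad\text{and}\qquad\cX_2\cup\Bigl\{\bigcup\cX_1\Bigr\}. \]
Both have at least three and fewer than $\abs{\cQ_t}$ parts.
By Lemma~\ref{lem:sketch}, we obtain their sketches from the old one by Gaussian elimination.
The other nodes are unaffected.

There are fewer than $n$ merges to undo.
Nodes are never removed and the final tree has at most $n$ nodes, so we also divide a node fewer than $n$ times.
Each of these operations involves one sketch with at most $\theta_k+s$ elements, and takes time $2^{O(k)}s^{O(1)}$.
\end{proof}

\begin{corollary}\label{cor:finish}
Given a titanic tree as in Proposition~\ref{prop:unmerge}, we can find a branch-decomposition of $A$ of width at most $k$ in time $2^{O(k^2)}n$, and one of width at most $4k$ in time $2^{O(k)}n$.
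\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:KO}(a) or (b) to every $A_t$, and use Lemma~\ref{lem:glue}.
\end{proof}

\section{A quadratic algorithm}\label{sec:quadratic}

We now insert elements one at a time, as Fomin and Korhonen~\cite{FK2024} do for rank-width.
The case $U=W$ of the following proposition gives a quadratic algorithm over every field.
Later we need the case in which $U$ is much smaller than $W$.

\begin{proposition}\label{prop:dense}
Let $A$ be a $k$-instance on $W$ whose entries can be read in constant time, where $\abs W\ge2$.
Let $U\subseteq W$ be a nonempty set with $A[W\setminus U]=0$.
Then we can find a branch-decomposition of $A$ of width at most $4k$ in time $2^{O(k)}\abs U\abs W$.
\end{proposition}
\begin{proof}
We maintain a titanic tree $(T,\tau)$ of the $k$-instance $A[W']$, with $\abs{\cQ_t}\le\theta_k$ for all $t$, for a growing set $W'\subseteq W$.
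We start with $W'=W\setminus U$, or with a single element if $U=W$.
If $\abs{W'}=1$, then one node suffices.
Otherwise $f_{A[W']}$ is identically zero, so we may merge pairs arbitrarily and apply Proposition~\ref{prop:unmerge}.

To insert an element $v$, let $W''=W'\cup\{v\}$.
We construct a merge sequence for $A[W'']$.
Root $T$ arbitrarily.
For a non-root node $t$, let $X_t$ be the set of elements mapped to $t$ or to its descendants.
The set $W'\setminus X_t$ is a part of $\cQ_t$, and so we have stored a set of at most $3k$ lines representing it in $A[W']$.
Adding the lines of $v$ gives a set of at most $6k$ lines that represents $W''\setminus X_t$ in $A[W'']$.

We visit the non-root nodes from the bottom up.
At $t$, we apply Lemma~\ref{lem:merge} with $\ell=6k$ to the current parts contained in $X_t$, which leaves at most $3^{6k}$ of them.
Since the children of $t$ have already been visited, there are at most $3^{6k}\theta_k$ such parts beforehand.
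At the root, at most $3^{6k}\theta_k+1$ parts remain, and we merge them all.

This gives a $2^{O(k)}$-merge sequence in time $2^{O(k)}\abs W$.
Proposition~\ref{prop:unmerge} turns it into a titanic tree of $A[W'']$ within the same time bound.
After at most $\abs U$ insertions we have $W'=W$, and we apply Corollary~\ref{cor:finish}.
\end{proof}

\section{Dividing the support graph}\label{sec:division}

Throughout this section, $\ell$ and $D$ are positive integers, $B$ is a partitioned matrix on an $n$-element set $V$ with $\bw(B)\le\ell$, $f=f_B$, and $G$ is the support graph of $B$.
The algorithms of this section look only at $G$.
The matrix and its branch-decompositions appear only in the analysis.

\begin{lemma}\label{lem:triangular}
Let $Q\subseteq V$, and let $u_1v_1,\ldots,u_pv_p$ be edges of $G$ with $u_i\in Q$ and $v_i\notin Q$ for all $i$.
If $u_j$ is not adjacent to $v_i$ whenever $i<j$, then $p\le f(Q)$.
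\end{lemma}
\begin{proof}
For each $i$, choose a non-zero entry of $B$ that gives rise to the edge $u_iv_i$.
The chosen entries in $B[Q,\co Q]$ form the diagonal of a triangular submatrix, and so do those in $B[\co Q,Q]$.
\end{proof}

\begin{lemma}\label{lem:neighbors}
If $X\subseteq Q\subseteq V$ and every vertex of $X$ has degree at most $D$, then $\abs{N(X)\setminus Q}\le f(Q)D$.
\end{lemma}
\begin{proof}
Let $\{u_1,\ldots,u_p\}$ be a minimal subset of $X$ whose neighborhood contains $N(X)\setminus Q$.
By minimality, each $u_i$ has a neighbor $v_i\notin Q$ that is adjacent to no other $u_j$.
So $p\le f(Q)$ by Lemma~\ref{lem:triangular}.
\end{proof}

\subsection{Graphs of small maximum degree}

The following lemma uses repeated breadth-first layering, as in~\cite{KPR1993}.
We also delete the neighbors of vertices with many descendants.
This lets us bound the size of the components, and the bound is linear in $D$.

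\begin{lemma}\label{lem:separator}
Suppose that $G$ has maximum degree at most $D$, and let $r\ge2$ be an integer.
In time $O(\ell(r+D)n)$, we can find a set $Z$ with $\abs Z\le2\ell n/r$ such that every component of $G-Z$ has at most $3\ell r^2D$ vertices.
\end{lemma}
\begin{proof}
We make $\ell$ passes.
In each pass, we treat every component of the remaining graph as follows.
Let $K$ be its vertex set, and run a breadth-first search in $G[K]$ from any root.
Call a vertex \emph{heavy} if, in the search tree, it has more than $r^2D$ proper descendants at most $r$ levels below it.
We delete
\begin{itemize}
\item all vertices whose depth lies in one residue class modulo $r$, chosen so that there are at most $\abs K/r$ of them, and
\item all neighbors of heavy vertices.
\end{itemize}
Each vertex is counted for at most $r$ ancestors, and so there are at most $\abs K/(rD)$ heavy vertices.
Thus we delete at most $2\abs K/r$ vertices of $K$.
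The bounds on $\abs Z$ and on the running time follow.

Let $K'\subseteq K$ be the vertex set of a component left by this pass.
We claim that, for every $Q\subseteq K$ with $f_{B[K]}(Q)\le\ell$,
\begin{equation}\label{eq:drop}
\text{if }\abs{K'\cap Q}>\ell r^2D\text{ and }\abs{K'\setminus Q}>\ell r^2D,\text{ then }f_{B[K']}(K'\cap Q)<f_{B[K]}(Q).
\end{equation}
By symmetry, we may assume that the root is not in $Q$.
Let $v_1,\ldots,v_p$ be the vertices of $K\setminus Q$ that have a child in $Q$, in the order of the search, and let $u_i\in Q$ be a child of $v_i$.
The parent of a vertex is its earliest neighbor in the search, so $u_j$ is not adjacent to $v_i$ for $i<j$.
Lemma~\ref{lem:triangular}, applied to $B[K]$, gives $p\le\ell$.
Every vertex of $Q$ is a proper descendant of one of $v_1,\ldots,v_p$.
Hence some $v_i$ has more than $r^2D$ proper descendants in $K'$.

We show that $v_i$ has no neighbor in $K'$.
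The depths of the vertices of $K'$ lie strictly between $j$ and $j+r$ for some integer $j$.
If $v_i$ had a neighbor in $K'$, then its depth would be at least $j$.
Then $v_i$ would be heavy, and this neighbor would have been deleted, a contradiction.

It follows that $u_i\notin K'$, and also that $v_i\notin K'$ because $G[K']$ is connected.
Consider a non-zero entry giving rise to the edge $u_iv_i$.
By symmetry between rows and columns, suppose that its row is owned by $u_i$ and its column by $v_i$.
This column is zero on all rows owned by $K'$.
So adding this row and this column to $B[K'\cap Q,K'\setminus Q]$ increases the rank, and the result is a submatrix of $B[Q,K\setminus Q]$.
This proves~\eqref{eq:drop}.

Now suppose that a component with vertex set $K_\ell$ survives all passes and $\abs{K_\ell}>3\ell r^2D$.
A branch-decomposition of $B$ of width at most $\ell$ displays a set $Q$ for which both $K_\ell\cap Q$ and $K_\ell\setminus Q$ have more than $\ell r^2D$ elements.
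Let $K_i$ be the vertex set of the component containing $K_\ell$ after $i$ passes.
The value $f_{B[K_i]}(K_i\cap Q)$ is at most $\ell$ for $i=0$, and by~\eqref{eq:drop} it decreases with each pass.
So it is $0$ for $i=\ell$, which contradicts the connectedness of $G[K_\ell]$.
\end{proof}

\subsection{Vertices of large degree}

We will set the vertices of large degree aside and apply Lemma~\ref{lem:separator} to the rest.
The resulting components may be tiny and have many neighbors, and so we have to gather them into groups.
The following notion describes groups of which a cut of small rank splits only a few.

A sequence $U_1,\ldots,U_p$ of subsets of $V$ is a \emph{staircase} if there are pairwise disjoint sets $U_j^+\supseteq U_j$ such that each $G[U_j^+]$ is connected, $\abs{U_j^+\setminus U_j}\le1$, and there is no edge between $U_j$ and $U_i^+$ whenever $i<j$.

\begin{lemma}\label{lem:staircase}
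Let $U_1,\ldots,U_p$ be a staircase.
\begin{enumerate}[label=\rm(\alph*)]
\item Every $Q\subseteq V$ splits at most $2f(Q)$ of the sets $U_j^+$.
\item Suppose that each $U_j$ consists of at most $a$ vertices, all of degree at most $D$, and that $N[U_j]\subseteq W$ for all $j$.
Then, for every positive integer $b$, the sets $U_j$ with $\abs{N[U_j]}>b+2\ell D$ have total size at most $20\ell a\abs W/b$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Q$ splits $U_j^+$, then $G[U_j^+]$ has an edge $u_jv_j$ with exactly one end in $Q$, and we may assume that $u_j\in U_j$.
For $i<j$, the vertex $u_j$ is not adjacent to $v_i$.
Applying Lemma~\ref{lem:triangular} to $Q$ and to $\co Q$ proves~(a).

For (b), we may assume that $\abs W>b$.
By Lemma~\ref{lem:clusters}, we can partition $V$ into at most $5\abs W/b$ sets $Q$ with $\abs{Q\cap W}\le b$ and $f(Q)\le2\ell$.
By (a), all but at most $20\ell\abs W/b$ of the sets $U_j$ are contained in a single part $Q$.
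For these, Lemma~\ref{lem:neighbors} gives $\abs{N[U_j]}\le\abs{Q\cap W}+2\ell D\le b+2\ell D$.
\end{proof}

Here is the main result of this section.

\begin{proposition}\label{prop:division}
Suppose that $G$ is connected, and let $q$ be a positive integer.
Let $H_0\subseteq V$ be a nonempty set of at most $2n/q$ vertices such that all other vertices have degree at most $D$.
Given $H_0$ and the adjacency lists of the vertices outside $H_0$, in time $(\ell q)^{O(1)}nD$ we can find a family $\cU$ of disjoint nonempty subsets of $V\setminus H_0$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item $\abs{N[U]}\le(\ell q)^{O(1)}D$ for every $U\in\cU$,
\item at most $5n/q$ vertices lie outside $\bigcup\cU$, and
\item $\sum_{U\in\cU}f(U)\le360\ell^2n/q$.
\end{enumerate}
Here $(\ell q)^{O(1)}$ may include an absolute constant factor.
\end{proposition}
\begin{proof}
Let $r=2\ell q$ and
\[ a_1=3\ell r^2D,\qquad a_2=20\ell qa_1+2\ell D,\qquad a_3=qa_2,\qquad a_4=200\ell qa_3+2\ell D. \]
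Apply Lemma~\ref{lem:separator} to $B[V\setminus H_0]$ to obtain $Z$, and let $H=H_0\cup Z$.
Then $\abs H\le3n/q$, and every component of $G-H$ has at most $a_1$ vertices.
We identify components with their vertex sets.
They form a staircase with $K^+=K$ for each component $K$.
We discard those with $\abs{N[K]}>a_2$.
By Lemma~\ref{lem:staircase}(b) with $W=V$, this discards at most $n/q$ vertices.
From now on, we consider only the remaining components.

For $h\in H$, let $w(h)$ be the total size of the components adjacent to $h$.
Then
\begin{equation}\label{eq:weights}
\sum_{h\in H}w(h)=\sum_K\abs K\abs{N(K)}\le a_2n.
\end{equation}
Order $H$ by nondecreasing $w$, and assign each component to its first neighbor in this order.
Such a neighbor exists because $G$ is connected and $H\neq\emptyset$.
For each $h$, greedily gather the components assigned to $h$ into nonempty sets $U_{h,1},U_{h,2},\ldots$, each of size at most $2a_3$, so that all but the last have size at least $a_3$.
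Let $\cU$ consist of those sets $U_{h,i}$ with $\abs{N[U_{h,i}]}\le a_4$.
Then (i) holds.
All neighborhoods can be computed in total time $O(nD)$, and $H$ can be ordered by bucket sort since $w(h)\le n$.
So the running time is as claimed.

To prove (ii) and (iii), we consider each index $i$ separately.
Let
\[ H_i=\{h\in H:w(h)\ge(i-1)a_3\}. \]
If $U_{h,i}$ exists, then $h\in H_i$.
No neighbor of $U_{h,i}$ comes before $h$, and so $N(U_{h,i})\subseteq H_i$.
For the same reason, the sets $U_{h,i}$ with this index $i$, listed in the order of $h$, form a staircase with $U_{h,i}^+=U_{h,i}\cup\{h\}$.
By~\eqref{eq:weights},
\begin{equation}\label{eq:layers}
\sum_{i\ge1}\abs{H_i}\le\sum_{h\in H}\Bigl(1+\frac{w(h)}{a_3}\Bigr)\le\frac{4n}q.
\end{equation}

Let $W_i=H_i\cup\bigcup_hU_{h,i}$, so that $\sum_i\abs{W_i}\le5n$.
Apply Lemma~\ref{lem:staircase}(b) to each of these staircases, with $W=W_i$, $a=2a_3$, and $b=200\ell qa_3$.
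It shows that the sets $U_{h,i}$ not in $\cU$ have total size at most $20\ell\cdot2a_3\cdot5n/b=n/q$.
Together with $H$ and the discarded components, this accounts for at most $5n/q$ vertices, which proves~(ii).

For (iii), fix $i$ with $H_i\ne\emptyset$.
By Lemma~\ref{lem:clusters} with $S=H_i$ and $s=1$, we can partition $V$ into at most $5\abs{H_i}$ sets of value at most $2\ell$, each containing at most one vertex of $H_i$.
Singletons have value at most $\ell$.
So removing $H_i$ gives a partition of $V\setminus H_i$ into at most $5\abs{H_i}$ sets $Q$ with $f(Q)\le3\ell$.

If such a set $Q$ meets $U_{h,i}$, then it splits $U_{h,i}^+$, because $h\notin Q$.
By Lemma~\ref{lem:staircase}(a), this happens for at most $6\ell$ vertices $h$.
Moreover, every neighbor of $Q\cap U_{h,i}$ lies in $U_{h,i}\setminus Q$ or in $H_i$, and therefore outside $Q$.
Hence $f(Q\cap U_{h,i})\le f(Q)\le3\ell$.
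It follows that
\[ \sum_hf(U_{h,i})\le\sum_Q\sum_hf(Q\cap U_{h,i})\le5\abs{H_i}\cdot6\ell\cdot3\ell=90\ell^2\abs{H_i}. \]
Summing over $i$ and using~\eqref{eq:layers} gives~(iii).
\end{proof}

\section{Finding a branch-decomposition in linear time}\label{sec:linear}

Let $A$ be a $k$-instance with a connected support graph.
We fix the constants
\[ \ell=3k,\qquad s=20\cdot3^{16\ell},\qquad q=3000\ell^2s. \]
For each line of $A$, we store the list of its non-zero entries, and we never modify these lists.
As we perform merges, we record for each line whether it belongs to a current set $L_Y$, and if so, to which.
The \emph{load} of a part $Y$ is the sum of the lengths of the lists of the lines in $L_Y$.
Thus we can list the non-zero entries of the current sketch in the lines of $Y$ in time proportional to $k$ plus the load of $Y$.

\begin{proposition}\label{prop:halve}
Suppose that some merges have produced a partition $\cP$ with $p>q$ parts, and let $D$ be the $\lceil p/q\rceil$-th largest load of a part.
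Then in time $2^{O(k)}pD$ we can perform merges of size at most $s$ that leave at most $p/2$ parts.
\end{proposition}
\begin{proof}
Let $B$ be the current sketch, and let $G$ be its support graph.
In this proof, sets and complements refer to the ground set $\cP$ of $B$.
By~\eqref{eq:invariant}, $\bw(B)\le\ell$ and every element of $B$ owns at most $\ell$ lines.
Since $f_B=f_A^\cP$ is positive on all proper nonempty sets, $G$ is connected.
In particular, $D\ge1$.

Using linear-time selection, find a set $H_0$ of $\lceil p/q\rceil\le2p/q$ elements of largest load.
All other elements have load at most $D$.
So they have degree at most $D$ in $G$, and we can build their adjacency lists in time $O(\ell pD)$.
Let $\cU$ be the family given by Proposition~\ref{prop:division}.

Let $U\in\cU$ and $W=N[U]$.
Let $B_U$ be obtained from $B[W]$ by replacing the block $B[W\setminus U]$ with zeros.
By the subadditivity of rank, for all $Q\subseteq W$ we have
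\[ f_{B_U}(Q)\le f_{B[W]}(Q)+f_{B[W\setminus U]}(Q\setminus U)\le2f_{B[W]}(Q). \]
Hence $B_U$ is a $2\ell$-instance.
All its non-zero entries lie in lines of $U$, and we copy these lines into arrays of total size $O(\ell^2\abs U\abs W)$.
Proposition~\ref{prop:dense} now gives a branch-decomposition of $B_U$ of width at most $8\ell$ in time $2^{O(k)}\abs U\abs W\le2^{O(k)}\abs UD$.
By Lemma~\ref{lem:clusters}, we partition $W$ into at most $1+5\abs U/s$ sets $Q$ with $\abs{Q\cap U}\le s$ and $f_{B_U}(Q)\le16\ell$.
We call the nonempty sets $Q\cap U$ the \emph{pieces} of $U$.
A piece $X$ is \emph{good} if $f_B(X)\le16\ell$.

We claim that all but at most $f_B(U)$ pieces of $U$ are good.
Let $L$ be a minimal set representing $\co U$ in $B$.
It has $f_B(U)$ lines, and by minimality their owners lie in $W\setminus U$.
Suppose that $Q$ contains none of these owners, and let $X=Q\cap U$.
Every column of $B[X,\co X]$ either is owned by $U\setminus X$ or is a linear combination of the columns in $L$.
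All these columns have owners in $W\setminus Q$, and their entries in the rows of $X$ are the same in $B_U$ as in $B$.
So $\rk B[X,\co X]\le\rk B_U[Q,W\setminus Q]$.
The same holds with rows and columns exchanged.
Therefore $f_B(X)\le f_{B_U}(Q)\le16\ell$, which proves the claim.

A piece $X$ owns at most $\ell s$ lines, and these have at most $sD$ non-zero entries.
So in time $(\ell s)^{O(1)}D$, Gaussian elimination finds a minimal set representing $\co X$ in $B$, and tells us whether $X$ is good.
By Lemma~\ref{lem:sketch}, this set also represents $\bigcup\co X$ in $A$, and so it stays valid when other pieces are merged.
After examining all pieces of all $U\in\cU$, we apply Lemma~\ref{lem:merge} to each good piece, which reduces it to at most $3^{16\ell}$ parts.
The total time is $2^{O(k)}pD$.

It remains to count the parts.
Let $F=\sum_{U\in\cU}f_B(U)\le360\ell^2p/q$.
Since $G$ is connected, $\abs\cU\le F$.
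So there are at most $F+5p/s$ pieces, of which at most $F$ are not good.
The number of remaining parts is at most
\[ \frac{5p}q+sF+3^{16\ell}\Bigl(F+\frac{5p}s\Bigr)\le\frac{725\ell^2s\,p}{q}+\frac p4\le\frac p2.\qedhere \]
\end{proof}

\begin{proposition}\label{prop:sequence}
Let $A$ be a $k$-instance with $n\ge2$ elements, $z$ non-zero entries, and a connected support graph.
Then we can find a $2^{O(k)}$-merge sequence for $A$ in time $2^{O(k)}(n+z)$.
\end{proposition}
\begin{proof}
We apply Proposition~\ref{prop:halve} until at most $q$ parts remain, and then we merge them all.
Let $p_i$ and $D_i$ be the values of $p$ and $D$ in the $i$-th round.
It suffices to show that $\sum_ip_iD_i\le4\ell qz$.

Let $d_1\ge d_2\ge\cdots$ be the numbers of non-zero entries in the lines of $A$, so that $\sum_jd_j=2z$.
Let $x_i=p_i/q$.
In round $i$, there are $\lceil x_i\rceil$ parts of load at least $D_i$, and each of them keeps a line with at least $D_i/\ell$ non-zero entries.
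Hence $D_i\le\ell d_{\lceil x_i\rceil}$, and
\[ p_iD_i\le\ell q\,x_id_{\lceil x_i\rceil}\le2\ell q\int_{x_i/2}^{x_i}d_{\lceil x\rceil}\,dx. \]
Since $x_{i+1}\le x_i/2$, the intervals of integration do not overlap.
So the integrals sum to at most $\sum_jd_j=2z$.
\end{proof}

We can now prove our main result in its general form.

\begin{theorem}\label{thm:general}
Let $k$ be a positive integer.
Let $A$ be a partitioned matrix over an arbitrary field, with $z$ non-zero entries and $n\ge2$ elements, each of which owns at most $3k$ lines.
In time $2^{O(k)}z+2^{O(k^2)}n$, we can find a branch-decomposition of $A$ of width at most $k$ or conclude that $\bw(A)>k$.
If we allow the decomposition to have width at most $4k$, then time $2^{O(k)}(n+z)$ suffices.
\end{theorem}
\begin{proof}
The function $f_A$ is the sum of the corresponding functions of the components of the support graph.
So decompositions of the components can be joined without increasing the width, and we may assume that the support graph is connected.

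Suppose first that $\bw(A)\le k$.
We find a merge sequence by Proposition~\ref{prop:sequence}, and then we apply Proposition~\ref{prop:unmerge} and Corollary~\ref{cor:finish}.
To answer a query about a line, we mark the listed lines and scan the non-zero entries of that line.
As there is at most one query about each line, all queries take time $O(z)+2^{O(k)}n$.
This gives the stated bounds.

On an arbitrary input, we run the same algorithm, and report that $\bw(A)>k$ if some step fails or the time bound is exceeded.
By the previous paragraph, such a report is correct.
Suppose instead that the algorithm returns a decomposition.
The validity of the sets $L_X$ and of the sketches $A_t$ rests only on Lemma~\ref{lem:sketch}, which holds for every matrix.
Each $A_t$ was decomposed with the required width, and the gluing in Lemma~\ref{lem:glue} needs nothing more.
So the output has the required width.
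\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write the representation as $(I\mid A)$ and let each line of $A$ be its own owner.
By Lemma~\ref{lem:matroid}, $f_A=\lambda_M$.
Now apply Theorem~\ref{thm:general}.
\end{proof}

\section{Rank-width and clique-width}\label{sec:graphs}

Let $\sigma$ be an involution of $\F$ such that $x\mapsto\sigma(x)/\sigma(1)$ is an automorphism.
Following Kant\'e and Rao~\cite{KR2013}, a $V\times V$ matrix $A$ is \emph{$\sigma$-symmetric} if $A_{uv}=\sigma(A_{vu})$ for all $u,v$.
Its \emph{rank-decompositions} and its \emph{rank-width} are the branch-decompositions and the branch-width of the function $X\mapsto\rk A[X,\co X]$.
The rank-width of a graph is that of its adjacency matrix over $\F_2$.
The rank-width of a directed graph is that of a $\sigma$-symmetric matrix over $\F_4$ whose $uv$-entry records which of the arcs $uv$ and $vu$ are present, and is zero if neither is~\cite{KR2013}.

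\begin{proof}[Proof of Theorem~\ref{thm:rankwidth}]
In each case we have a $\sigma$-symmetric matrix $A$ with at most $2m$ non-zero entries.
Let each $v\in V$ own the row and the column indexed by $v$.
Applying $\sigma$ to all entries preserves rank, and so $f_A(X)=2\rk A[X,\co X]$.
We apply Theorem~\ref{thm:general} with $2k$ in place of $k$.
\end{proof}

A \emph{clique-width expression} builds a vertex-labelled graph from single vertices by three operations: taking a disjoint union, adding all edges between two distinct label classes, and renaming a label.
The \emph{clique-width} is the least number of labels needed, and it is at least the rank-width~\cite{OS2006}.
We use the same idea as Oum and Seymour~\cite{OS2006} to obtain an expression, and we check that it can be carried out in linear time.

\begin{proof}[Proof of Corollary~\ref{cor:mso}]
We may assume that the graph is connected and has at least two vertices.
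Its adjacency matrix $A$ is a $2k$-instance, and Proposition~\ref{prop:sequence} gives a $2^{O(k)}$-merge sequence.
For each part $Y$ that occurs, we build an expression for the subgraph induced by $Y$.
In it, the label of $v\in Y$ is a pair $(\alpha_v,\beta_v)$ of coefficient vectors.
They express the row of $v$ in $A[Y,\co Y]$ and the column of $v$ in $A[\co Y,Y]$ in terms of the lines in $L_Y$.
Since $\abs{L_Y}\le6k$, there are at most $2^{6k}$ such labels.

Consider a merge of $\cX$ into $X$.
We take the disjoint union of the expressions for the members of $\cX$, with a separate copy of the label set for each.
For $u\in Y$ and $v\in Y'$ in distinct members, $A_{uv}=\alpha_u^TC\beta_v$, where $C$ is the submatrix formed by the rows in $L_Y$ and the columns in $L_{Y'}$.
So the missing edges can be added by joining label classes.
We then rename the labels by expressing the lines of each $L_Y$ in terms of those of $L_X$.
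The matrices $C$ and these linear relations can be read from the sketch $A_t$ just after the merge is undone in Proposition~\ref{prop:unmerge}.
Thus each merge needs $2^{O(k)}$ labels and $2^{O(k)}$ time.
The second statement follows from~\cite{CMR2000}.
\end{proof}

\section{Hardness from matrix singularity}\label{sec:lower}

As observed in~\cite{CKO2026}, a non-singular matrix represents a matroid of branch-width $0$.
Like the reductions there, ours uses tensor products.
We arrange that a single vector in the kernel produces a minor of large branch-width.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $P$ be the bipartite adjacency matrix of the $t\times t$ grid, viewed over $\F$, and say that it has $b$ rows and $a$ columns.
Let $M_0=M(I_a\mid P^T)$.
Every set $Q$ containing between one third and two thirds of the vertices of the grid has $\abs{N(Q)}=\Omega(t)$.
By Lemmas~\ref{lem:matroid} and~\ref{lem:neighbors}, $\lambda_{M_0}(Q)\ge\abs{N(Q)}/4$.
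So we can fix $t$, depending only on $g$, such that $\bw(M_0)>g$.

Given an $n\times n$ matrix $A$, we construct in time $O(n^2)$ the square matrix
\[ A'=\begin{pmatrix}I_a\otimes A&0\\P\otimes I_n&-I_{bn}\end{pmatrix} \]
of order $(a+b)n$.
If $A$ is non-singular, then so is $A'$, and $\bw(M(A'))=0$.

Suppose that $A$ is singular.
The kernel of $A'$ consists of the vectors $(x_1,\ldots,x_a,y_1,\ldots,y_b)$ with $x_1,\ldots,x_a\in\ker A$ and $y_i=\sum_{j}P_{ij}x_j$.
Choose a coordinate on which some vector of $\ker A$ is non-zero.
Projecting $\ker A'$ onto this coordinate in each of the $a+b$ blocks gives $\{(\xi,P\xi):\xi\in\F^a\}$, which is the row space of $(I_a\mid P^T)$.
The dual of $M(A')$ is represented by any matrix with row space $\ker A'$, and so it has $M_0$ as a restriction.
Duality preserves the connectivity function, and deletion does not increase branch-width; see~\cite{Oxley2011}.
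Hence $\bw(M(A'))>g$.

Therefore the assumed algorithm, run on $A'$, concludes that $\bw(M(A'))>k$ if and only if $A$ is singular.
\end{proof}

Let $\underline{\mathrm R}(n)$ be the border rank of $n\times n$ matrix multiplication over $\F$.
Bini~\cite{Bini1980} showed that $\omega_\F=\inf\{\alpha:\underline{\mathrm R}(n)=O(n^\alpha)\}$.
We need the following special case of a theorem of Andrews.

\begin{theorem}[Andrews~{\cite[Theorem~3.4]{Andrews2022}}]\label{thm:andrews}
Over a field of characteristic zero, every algebraic circuit that computes a non-zero multiple of the generic $4n\times4n$ determinant has at least $\underline{\mathrm R}(n)/6$ multiplication gates.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
Every entry of $A'$ is an entry of $A$ or a constant.
So the reduction above gives computation trees of depth $O(n^\alpha)$ that decide singularity.
Follow the path of such a tree on a matrix of indeterminates.
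By storing each rational function on this path as a numerator and a denominator, we compute all these polynomials with a division-free circuit of size $O(n^\alpha)$.
We may assume that each test compares a computed value with zero.
Let $h$ be the product of those numerators and denominators that are not identically zero.
Then $h\ne0$, and $h$ has a circuit of size $O(n^\alpha)$.

All matrices $A$ with $h(A)\ne0$ follow this path, and since $\F$ is infinite, some of them are non-singular.
Hence $h$ vanishes on all singular matrices, and so it is a multiple of the determinant.
Theorem~\ref{thm:andrews} now gives $\underline{\mathrm R}(n)=O(n^\alpha)$, and therefore $\alpha\ge\omega_\F$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADWXXZ2025}
J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou, \emph{More asymmetry yields faster matrix multiplication}, Proc. SODA 2025.

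\bibitem{Andrews2022}
R.~Andrews, \emph{On matrix multiplication and polynomial identity testing}, Proc. FOCS 2022; arXiv:2208.01078.

\bibitem{Bini1980}
D.~Bini, \emph{Relations between exact and approximate bilinear algorithms. Applications}, Calcolo \textbf{17} (1980), 87--97.

\bibitem{Bodlaender1996}
H.~L. Bodlaender, \emph{A linear-time algorithm for finding tree-decompositions of small treewidth}, SIAM J. Comput. \textbf{25} (1996), 1305--1317.

\bibitem{BT1997}
H.~L. Bodlaender and D.~M. Thilikos, \emph{Constructive linear time algorithms for branchwidth}, Proc. ICALP 1997.

\bibitem{CKO2026}
M.~Choi, T.~Korhonen, and S.~Oum, \emph{Branch-width of represented matroids in matrix multiplication time}, arXiv:2605.14428, 2026.

\bibitem{CMR2000}
B.~Courcelle, J.~A. Makowsky, and U.~Rotics, \emph{Linear time solvable optimization problems on graphs of bounded clique-width}, Theory Comput. Syst. \textbf{33} (2000), 125--150.

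\bibitem{FK2024}
F.~V. Fomin and T.~Korhonen, \emph{Fast FPT-approximation of branchwidth}, SIAM J. Comput. \textbf{53} (2024).

\bibitem{Hlineny2005}
P.~Hlin\v{e}n\'y, \emph{A parametrized algorithm for matroid branch-width}, SIAM J. Comput. \textbf{35} (2005), 259--277.

\bibitem{Hlineny2006}
P.~Hlin\v{e}n\'y, \emph{Branch-width, parse trees, and monadic second-order logic for matroids}, J. Combin. Theory Ser. B \textbf{96} (2006), 325--351.

\bibitem{HO2008}
P.~Hlin\v{e}n\'y and S.~Oum, \emph{Finding branch-decompositions and rank-decompositions}, SIAM J. Comput. \textbf{38} (2008), 1012--1032.

\bibitem{IMH1982}
O.~H. Ibarra, S.~Moran, and R.~Hui, \emph{A generalization of the fast LUP matrix decomposition algorithm and applications}, J. Algorithms \textbf{3} (1982), 45--56.

\bibitem{JKO2021}
J.~Jeong, E.~J. Kim, and S.~Oum, \emph{Finding branch-decompositions of matroids, hypergraphs, and more}, SIAM J. Discrete Math. \textbf{35} (2021), 2544--2617.

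\bibitem{KR2013}
M.~M. Kant\'e and M.~Rao, \emph{The rank-width of edge-coloured graphs}, Theory Comput. Syst. \textbf{52} (2013), 599--644.

\bibitem{KPR1993}
P.~Klein, S.~A. Plotkin, and S.~Rao, \emph{Excluded minors, network decomposition, and multicommodity flow}, Proc. STOC 1993.

\bibitem{Korhonen2025}
T.~Korhonen, \emph{Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more}, Proc. STOC 2025.

\bibitem{KO2026}
T.~Korhonen and S.~Oum, \emph{Branch-width of connectivity functions is fixed-parameter tractable}, arXiv:2601.04756, 2026.

\bibitem{KS2024}
T.~Korhonen and M.~Soko\l{}owski, \emph{Almost-linear time parameterized algorithm for rankwidth via dynamic rankwidth}, Proc. STOC 2024; arXiv:2402.12364.

\bibitem{OS2006}
S.~Oum and P.~Seymour, \emph{Approximating clique-width and branch-width}, J. Combin. Theory Ser. B \textbf{96} (2006), 514--528.

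\bibitem{Oxley2011}
J.~Oxley, \emph{Matroid theory}, second ed., Oxford University Press, 2011.

\bibitem{RS1991}
N.~Robertson and P.~D. Seymour, \emph{Graph minors. X. Obstructions to tree-decomposition}, J. Combin. Theory Ser. B \textbf{52} (1991), 153--190.

\end{thebibliography}

\end{document}
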